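\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Strange duality for manifolds of K3$^{[n]}$-type]{Strange duality for polarized hyperk\"ahler manifolds of K3$^{[n]}$-type}
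\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a primitive ample line bundle of square $2m-2$ on a hyperk\"ahler manifold $X$ of K3$^{[n]}$-type. Its period determines a manifold $X'$ of K3$^{[m]}$-type with a nef line bundle $L'$ of square $2n-2$. We construct a theta divisor in $X\times X'$ and prove that it makes $H^0(X,L)$ and $H^0(X',L')$ dual to each other. The manifold $X$ need not be a moduli space of sheaves, and $(X,L)$ need not be general.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Moduli spaces of stable sheaves on K3 surfaces are the basic examples of hyperk\"ahler manifolds of K3$^{[n]}$-type. They are accessible because their geometry can be read on the surface. For instance, Perego \cite{Per} looked for their K\"ahler classes among the determinant classes, and conjectured that the moduli spaces of \cite{PT} over non-projective surfaces are always K\"ahler. Liu and Shen \cite{LS} have now proved this.

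Even so, the very general manifold of K3$^{[n]}$-type, polarized or not, is not such a moduli space. One would like to know how much of the modular geometry survives on it. We answer this question for the sections of a polarization.

Let $v$ and $w$ be orthogonal Mukai vectors on a K3 surface. The pairs $(E,F)$ with $\Hom(F,E)\neq0$ should form a divisor in the product of the two moduli spaces. The \emph{strange duality} of Le Potier, studied on K3 surfaces by O'Grady \cite{OG1} and by Marian and Oprea \cite{MO2}, predicts that this divisor makes the spaces of sections of two determinant line bundles dual. Marian and Oprea, with an appendix by Yoshioka, proved it on generic K3 surfaces for sheaves whose first Chern class is the primitive polarization, under numerical conditions. They also treated elliptic K3 surfaces in fiber degree one \cite{MO2,MO3}.

There are signs that the duality does not need the surface. Apostolov \cite{Ap} observed that lattice theory identifies components of moduli spaces of polarized manifolds of K3$^{[n]}$-type for different values of $n$. For fourfolds with a polarization of square $2$, O'Grady \cite{OG2} showed that the resulting involution is the projective duality of EPW sextics. In this paper we prove the duality in every dimension, for every degree and divisibility of a primitive polarization, and at every point of the moduli space.

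\subsection{Main definitions and notations}

We work over $\C$. Let $\Lambda=U^{4}\oplus E_8(-1)^{2}$ be the Mukai lattice. Throughout, $v,w$ are primitive vectors with
$$(v,w)=0,\qquad v^2=2n-2,\qquad w^2=2m-2,\qquad n,m\geq2.$$
They need not span a primitive sublattice. We put
$$h=\binom{n+m}{n},\qquad Z(a)=(w,a)+i(v,a).$$
The lattice $T=\{v,w\}^\perp$ has signature $(2,20)$, and $a_T$ denotes the projection of $a$ to $T\otimes\mathbb Q$. Let $\Omega$ be one of the two components of the period domain of $T$. Each $t\in\Omega$ defines a Hodge structure $\Lambda_t$ on $\Lambda$.

Let $\cW\subset\Omega$ be the union of the hyperplanes $a^\perp$, for $a\in\Lambda$ with
\begin{equation}\label{eq:walls}
a_T\neq0,\qquad a^2\geq-2,\qquad Z(a)\in[0,Z(v)]\cup[0,Z(w)].
\end{equation}
It is locally finite, because $a_T$ lies in the dual lattice $T^*$ and $a_T^2$ is bounded below. Let $\Omega^\circ\supset\Omega\setminus\cW$ be the complement of the hyperplanes $\delta^\perp$ with $\delta\in T$, $\delta^2=-2$.

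By Markman \cite[Section 9]{Ma}, a manifold $X$ of K3$^{[n]}$-type has a distinguished $O(\Lambda)$-orbit of primitive embeddings $H^2(X,\mathbb Z)\to\Lambda$.

\begin{defn}
A \textbf{$(v,w)$-marked manifold} of period $t\in\Omega$ is a hyperk\"ahler manifold $X$ of K3$^{[n]}$-type with a nef line bundle $L$ and a distinguished embedding which has image $v^\perp$, and sends $c_1(L)$ to $w$ and $H^{2,0}(X)$ to $t$. A \textbf{dual} of it is a $(w,v)$-marked manifold $(X',L')$ of the same period.
\end{defn}

We use the following consequences of the Torelli theorem \cite[Theorems 1.3, 5.16, 9.8]{Ma} and of the description of the ample cone \cite{BHT}. Marked manifolds exist for every $t\in\Omega$. For $t\notin\cW$ they are unique up to a unique isomorphism, and $L$ is ample. Every $X$ of K3$^{[n]}$-type with a primitive ample $L$ can be marked, for suitable $v,w,\Omega$, and its period lies in $\Omega^\circ$.

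As $L$ and $L'$ are nef and big, they have no higher cohomology, and Riemann--Roch gives $h^0(L)=h^0(L')=h$. The linear systems $|L\boxtimes L'|$ on $X\times X'$ form a holomorphic projective bundle $\PP(\VV\otimes\VV')$ over $\Omega$ (see Section \ref{sec:bundles}). A point of it is \emph{non-degenerate} if the corresponding tensor has rank $h$.

Let now $S$ be a projective K3 surface, with $v,w$ algebraic classes in its Mukai lattice $\widetilde H(S,\mathbb Z)$. Let $\Stab^\dagger(S)$ be Bridgeland's component of the space of stability conditions \cite{Br}.

\begin{defn}
A stability condition $\sigma\in\Stab^\dagger(S)$ is \textbf{adapted} to $(v,w)$ if its central charge is $Z$.
\end{defn}

Let $\tau$ be close to an adapted $\sigma$ and generic for $v$ and $w$. Let $M=M_\tau(v)$ and $M'=M_\tau(w)$ be the moduli spaces of stable objects, of phases close to $1/2$ and $0$. They are projective manifolds of K3$^{[n]}$- and K3$^{[m]}$-type \cite{BM1}, with possibly twisted universal families $\cE$ and $\cF$. For families, $\RHom$ is taken along $S$. Fix $E_0\in M$ and $F_0\in M'$, and put
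$$L=\det\RHom(F_0,\cE)^{-1},\qquad L'=\det\RHom(\cF,E_0)^{-1}.$$
These are positive multiples of the nef classes attached to $\sigma$ in \cite{BM1}. The Mukai isomorphisms, with the appropriate signs, make $(M,L)$ a $(v,w)$-marked manifold and $(M',L')$ a dual of it.

By stability and Serre duality, $\RHom(\cF,\cE)$ has amplitude $[0,1]$, and its rank is $0$. A complex $\cK=[d:K^0\to K^1]$ of this kind has a canonical section $\theta(\cK)=\det d$ of $\det\cK^{-1}$. We obtain
$$\theta\in H^0(M\times M',L\boxtimes L'),$$
vanishing exactly where $\Hom(F,E)\neq0$.

\begin{defn}
A \textbf{model} of $t\in\Omega$ is a projective K3 surface $S$ with a Hodge isometry $\widetilde H(S,\mathbb Z)\simeq\Lambda_t$ and an adapted stability condition.
\end{defn}

If $t\notin\cW$, the adapted stability condition is generic for $v$ and $w$, and we take $\tau=\sigma$. The periods which have a model are dense in $\Omega$, but they lie on countably many hyperplanes.

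\subsection{Main results and structure of the paper}

Our main result is the following.

\begin{thm}\label{thm:main}
There is a unique holomorphic section $t\mapsto\Theta_t$ of $\PP(\VV\otimes\VV')$ over $\Omega^\circ$ such that, for every model of every $t\notin\cW$,
$$\Theta_t=\operatorname{div}(\theta).$$
The divisor $\Theta_t$ is non-degenerate for every $t\in\Omega^\circ$.
\end{thm}

\begin{cor}
Let $X$ be any hyperk\"ahler manifold of K3$^{[n]}$-type, $n\geq2$, with a primitive ample line bundle $L$. Choose a marking, of period $t$, and a dual $(X',L')$. Then $\Theta_t\subset X\times X'$ induces an isomorphism, well defined up to a scalar,
$$H^0(X,L)^*\simeq H^0(X',L').$$
In particular $|L|$ is spanned by the divisors cut by $\Theta_t$ on the slices $X\times\{x'\}$. The rational map defined by $|L|$ is the map $X\dashrightarrow|L'|$ sending $x$ to $\Theta_t|_{\{x\}\times X'}$.
\end{cor}

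The proof has three steps. The first one, in Section \ref{sec:k3}, concerns the periods which have a model.

\begin{thm}\label{thm:k3}
Let $S$ be a projective K3 surface and $\sigma$ a stability condition adapted to $(v,w)$. If $\tau$ is sufficiently close to $\sigma$ and generic for $v$ and $w$, then $\theta$ is non-degenerate.
\end{thm}

We borrow from Belkale \cite{Bel} and Marian--Oprea \cite{MO1} the idea of testing $\theta$ on the subobjects and quotients of a fixed object; see \cite{BGJ} for del Pezzo surfaces. On a K3 surface the relevant Quot scheme is virtually a curve rather than a finite set. We therefore replace the count of its points by a residue, and show that this residue does not depend on the object.

In Section \ref{sec:rigid} we prove that the complex $\RHom(\cF,\cE)$ is rigid when $v=(1,0,1-n)$. We start from a theorem of Addington on Hilbert schemes and cross walls.

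Section \ref{sec:global} proves Theorem \ref{thm:main}. Rigidity yields an algebraic extension of $\theta$ near the period $p$ of a K3 surface of Picard number $20$. Deforming a sheaf on a product of moduli spaces beyond the modular locus is an idea of Markman and Mehrotra \cite{MM}. We need no obstruction theory for this, because a dense set of discs through $p$ consists, within $\Omega^\circ$, of periods with a model. Theorem \ref{thm:k3}, applied along these discs, then shows that the extension has neither monodromy nor degenerations.

We do not treat non-primitive polarizations or the other deformation types.

\subsection{Cohomology of stacks of complexes}

Let $\tau\in\Stab^\dagger(S)$ have rational central charge. The derived stack of objects of class $v$ in its heart is quasi-smooth, with tangent complex $\RHom(E,E)[1]$. Harder--Narasimhan filtrations define a $\Theta$-stratification on it \cite{HL1,BL}, and we write $\bM$ for the semistable locus.

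For an unstable object, let $e_1,\dots,e_r$ be the classes of its Harder--Narasimhan factors $E_i$, by decreasing phase. Put
$$a_k=e_1+\dots+e_k,\qquad b_k=v-a_k\qquad(0<k<r).$$
On the center of the corresponding stratum, $\mathbb G_m$ acts on $E_i$ with weight $\lambda_i$, where $\lambda_1>\dots>\lambda_r$. We use the quantization theorem of Halpern-Leistner for quasi-smooth stacks \cite{HL2,HL3} in the following form.

\begin{thm}[Halpern-Leistner]\label{thm:hl}
Let $\bU\supset\bM$ be an open substack which is a finite union of strata, and let $G$ be a perfect complex on $\bU$. Suppose that on the center of each unstable stratum the weights of $G$ are smaller than
$$\eta=\sum_k(\lambda_k-\lambda_{k+1})(a_k,b_k).$$
Then $R\Gamma(\bU,G)\to R\Gamma(\bM,G)$ is an isomorphism.
\end{thm}

To fix the signs: the normal complex of a stratum is $\mathbb N=\bigoplus_{i<j}\RHom(E_i,E_j)[1]$ on the center. It has negative weights, and $\det\mathbb N$ has weight $-\eta$. The local cohomology of $G$ along the stratum is filtered by shifts of $G\otimes\det\mathbb N\otimes\operatorname{Sym}^j\mathbb N$. These have negative weights, so they have no cohomology.

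If $\tau$ is generic, the truncation of $\bM$ is a $\mathbb G_m$-gerbe over the smooth variety $M$, and the obstruction sheaf is the trivial line bundle. So, for $G$ of weight zero for the scalars, there is an exact triangle
\begin{equation}\label{eq:triangle}
R\Gamma(M,G)[1]\longrightarrow R\Gamma(\bM,G)\longrightarrow R\Gamma(M,G).
\end{equation}

\section{Strange duality on K3 surfaces}\label{sec:k3}

In this section we prove Theorem \ref{thm:k3}. After moving $\tau$ inside its chamber and acting by $\widetilde{GL}{}_2^+(\mathbb R)$, we may assume that $Z_\tau=Z+\zeta$, where $\zeta$ is small, rational, and zero on $v$ and $w$. Then the objects of $M$ have phase $1/2$ and those of $M'$ have phase $0$. Let $\mathcal P$ be the slicing of $\tau$, and put
$$H=H^0(M,L),\qquad H'=H^0(M',L').$$

\subsection{Extending sections to unstable objects}

Let $\bU$ be the derived stack of objects $E\in\mathcal P(0,1)$ of class $v$ such that $\operatorname{Re}Z_\tau(b_k)\leq w^2$ for every $k$. For such an object, the numbers $Z_\tau(b_k)=x+iy$ satisfy
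\begin{equation}\label{eq:rect}
0<x\leq w^2,\qquad 0<y<v^2.
\end{equation}
By the support property $\bU$ is a finite union of strata. It is open, by semicontinuity of the Harder--Narasimhan polygon. The formula $\det\RHom(F_0,E)^{-1}$ extends $L$ to $\bU$.

\begin{lem}\label{lem:extend}
We have $H^0(\bU,L)=H$, and $H^i(\bU,L)=0$ for $i>0$.
\end{lem}

\begin{proof}
By \eqref{eq:triangle} this holds with $\bM$ in place of $\bU$. The weight of $L$ on a stratum is
$$\sum_i\lambda_i(w,e_i)=-\sum_k(\lambda_k-\lambda_{k+1})(w,b_k).$$
By Theorem \ref{thm:hl} it is enough to show that $(w+a_k,b_k)>0$. Write $b=b_k$ and
$$g(x+iy)=x\Big(1-\frac{x}{w^2}\Big)+y\Big(1-\frac{y}{v^2}\Big).$$
The Mukai form is negative definite on the algebraic classes orthogonal to $v$ and $w$. With $\|b_T\|^2=-b_T^2$ we get
$$(w+a_k,b_k)=(v+w,b)-b^2=g\big(Z_\tau(b)-\zeta(b_T)\big)+\|b_T\|^2.$$
By \eqref{eq:rect} we have $g(Z_\tau(b))>0$, which settles the case $b_T=0$. Otherwise $\|b_T\|^2\geq1/(v^2w^2)$. The term $\zeta(b_T)$ changes $g$ by at most $C(|\zeta(b_T)|+|\zeta(b_T)|^2)$, with $C$ depending only on $v,w$. For $\zeta$ small this is less than $\|b_T\|^2$.
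\end{proof}

\begin{lem}\label{lem:cone}
Let $F_1\to V\xrightarrow{p}E_1\xrightarrow{e}F_1[1]$ be an exact triangle with $E_1\in M$, $F_1\in M'$ and $e\neq0$. Let $F\in M'$.
\begin{enumerate}
\item $\Ext^i(F,V)=0$ for $i\neq0,1$, and $\Ext^2(V,E_1)=0$.
\item The cone of every non-zero morphism $F\to V$ belongs to $\bU$.
\end{enumerate}
\end{lem}

\begin{proof}
A non-zero map from $V$ to a stable object of phase $0$ would restrict to an isomorphism on $F_1$, and split the triangle. Hence $V\in\mathcal P(0,1/2]$. Likewise a non-zero map $E_1\to V$ would split $p$. Now (1) follows from Serre duality.

The cone $E$ of $f:F\to V$ lies in $\mathcal P(0,1]$. A stable subobject of $E$ of phase $1$ would map isomorphically to $F[1]$, forcing $f=0$. So $E\in\mathcal P(0,1)$, and $0\to F\to V\to E\to0$ is exact in $\mathcal P[0,1)$. The preimage in $V$ of the $k$-th step of the Harder--Narasimhan filtration of $E$ has its phases in $[0,1/2]$. Therefore $\operatorname{Re}Z_\tau(w+a_k)\geq0$, that is, $\operatorname{Re}Z_\tau(b_k)\leq w^2$.
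\end{proof}

\subsection{A family of virtual curves}

For every $E\in M$ there is $F\in M'$ with $\Ext^1(E,F)\neq0$. Otherwise $\theta_E=\theta|_{\{E\}\times M'}$ would trivialize $L'$.

Pass to Brauer--Severi varieties over $M$ and $M'$ which carry universal families. Over their product, the lines in the spaces $\Ext^1(E,F)$ form a projective scheme. Let $B$ be a resolution of a component of it which dominates $M$. Then $B$ is smooth, projective and connected, and it carries a family of triangles as in Lemma \ref{lem:cone},
$$\cF_B\longrightarrow\cV\longrightarrow\cE_B\longrightarrow\cF_B[1].$$
We denote its fibers by $F_b,V_b,E_b$. The map $b\mapsto E_b$ is onto $M$.

Let $\mathfrak M'$ be the smooth classical stack of $\tau$-stable objects of class $w$. Let $Q\to B$ be the derived moduli space of pairs $(F,f)$, with $F\in\mathfrak M'$ and $f:F\to V_b$ non-zero. Explicitly, write $\RHom(\cF,\cV)=[K^0\to K^1]$ with twisted vector bundles on $M'\times B$. The bundle of lines $P=\PP(K^0)$ carries the untwisted family $F=\cF(-1)$, and $Q\subset P$ is the derived zero locus of the tautological section of $K^1(1)$.

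Thus $Q\to B$ is projective and quasi-smooth, of relative virtual dimension $(w^2+2)-w^2-1=1$. By Lemma \ref{lem:cone}, the cone $E$ of $f:F\to\cV$ defines a morphism $Q\to\bU$. We write $L(E)$ and $L'(F)$ for the pull-backs of $L$ and $L'$ to $Q$.

\begin{lem}\label{lem:omega}
The relative dualizing complex of $Q\to B$ is isomorphic to $L(E)\otimes L'(F)[1]$.
\end{lem}

\begin{proof}
The canonical bundle of $M'$ is trivial, and hence so is $\det\RHom(F,F)$. By adjunction, $\omega_{Q/B}=\det\RHom(F,\cV)^{-1}[1]$.

On the smooth variety $M'\times P$ consider
$$\det\RHom(\cF,\cV)^{-1}\otimes\det\RHom(\cF,F),$$
where $\cF$ comes from the first factor. This line bundle is untwisted because $(w,v)=0$. Its restriction to each slice $M'\times\{x\}$ has the first Chern class of $L'$. Since $H^1(M',\cO)=0$, it is the exterior product of $L'$ and of its restriction to $\{F_0\}\times P$. Restrict this isomorphism to the graph of $P\to M'$, and then to $Q$.
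\end{proof}

We fix such an isomorphism.

\subsection{A pairing on sections}

Let $\eps$ be a variable of cohomological degree $-1$, so that $\C[\eps]=\C\oplus\C[1]$. Put $Y[\eps]=Y\times\Spec\C[\eps]$.

Let $\Spec R\subset B$ be an affine open set. The deformations of $\cE_R$ over $R[\eps]$ are classified by $\Ext^2(\cE_R,\cE_R)$, which the Serre trace identifies with $R$. Let $\widetilde\cE$ be the deformation corresponding to $1$. For a family of complexes $G$ over a derived $R$-stack $Y$, put
$$\cN(G)=\det\RHom(G,\widetilde\cE)^{-1}\otimes\det\RHom(G,\cE_R).$$
This is a line bundle on $Y[\eps]$, trivialized on $Y$. It is untwisted even when $G$ is twisted. Together with its trivialization, it is multiplicative in exact triangles.

On $\bU_R[\eps]$ the line bundle $L\otimes\cN(E)$ is an extension of $L$ by $L[1]$. By Lemma \ref{lem:extend}, every $s\in H$ therefore has a unique lift
$$\widetilde s\in H^0(\bU_R[\eps],L\otimes\cN(E)).$$
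In the same way, every $s'\in H'$ has a unique lift $\widetilde s'$ to a section of $L'\otimes\cN(\cF)$ on $M'_R[\eps]$.

On $Q_R[\eps]$ we have $\cN(E)\otimes\cN(F)\simeq\cN(\cV)$. The right-hand side is pulled back from $\Spec R[\eps]$, to which its trivialization on $\Spec R$ extends uniquely up to homotopy. Hence $\widetilde s\,\widetilde s'$ is a section of $L(E)\otimes L'(F)$ on $Q_R[\eps]$. By Lemma \ref{lem:omega}, the trace of Grothendieck duality sends it to an element of $H^{-1}(R[\eps])=R\eps$. We write
$$\operatorname{Tr}(\widetilde s\,\widetilde s')=\psi(s,s')\,\eps.$$

The deformation $\widetilde\cE$ is unique up to isomorphism, and every step commutes with base change. So the elements $\psi(s,s')\in R$ glue to a regular function on $B$. As $B$ is projective and connected, \emph{this function is constant}. We have obtained a bilinear form
$$\psi:H\times H'\longrightarrow\C,$$
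which may be computed on any derived fiber $Q_b$.

\subsection{A residue formula}

The next lemma is a global form of the classical description of the socle of a complete intersection by a determinant \cite{Wi,SS}.

\begin{lem}\label{lem:residue}
Let $Y$ be a projective quasi-smooth derived scheme of virtual dimension $0$. Let $\cK$ be a perfect complex on $Y$ of amplitude $[0,1]$ and rank $0$. Suppose that $\cK$ has a section whose derived zero locus is a reduced classical point $y$. Then there is a non-zero linear form $c$ on the fiber of $\omega_Y\otimes\det\cK$ at $y$ such that
$$\operatorname{Tr}\big(g\cdot\theta(\cK)\big)=c(g(y))\qquad\text{for all }g\in H^0(Y,\omega_Y\otimes\det\cK).$$
\end{lem}

\begin{proof}
Represent $\cK$ by a morphism of vector bundles of rank $r\geq1$. Together with the section, it defines a morphism from $Y$ to
$$\mathcal Y=\big[\{(d,a)\in\operatorname{Mat}_r\times\C^r:da=0\}/GL_r\times GL_r\big].$$
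The equations $da=0$ form a regular sequence. The substack $\mathcal Z=\{a=0\}$ is smooth, of the same dimension as $\mathcal Y$, and by hypothesis $Y\times_{\mathcal Y}\mathcal Z=\{y\}$.

By Cramer's rule, $\theta=\det d$ factors as $\cO_{\mathcal Y}\to\cO_{\mathcal Z}\xrightarrow{j}\det\cK^{-1}$. The linkage formula gives $(da):(a)=(da,\det d)$. As $\mathcal Y$ is Gorenstein, it follows that $j$ induces an isomorphism
\begin{equation}\label{eq:link}
\cO_{\mathcal Z}\simeq R\mathcal Hom_{\mathcal Y}(\cO_{\mathcal Z},\det\cK^{-1}).
\end{equation}
Pulling back, we factor $\theta(\cK)$ as $\cO_Y\to\cO_y\xrightarrow{j_Y}\det\cK^{-1}$.

At $y$ the cotangent complex of $Y\to\mathcal Y$ is that of $\{y\}\to\mathcal Z$, so it has amplitude $[-1,0]$. Thus $Y\to\mathcal Y$ is quasi-smooth near $y$, and in particular of finite Tor-dimension there. Consequently \eqref{eq:link} commutes with pull-back, and $j_Y$ generates the line $\Hom(\cO_y,\det\cK^{-1})$. Multiplication by $g$ maps this line to $\Hom(\cO_y,\omega_Y)$ through the value $g(y)$. By duality, the trace is an isomorphism from the latter space to $\C$.
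\end{proof}

\subsection{The proof of Theorem \ref{thm:k3}}

Fix $b\in B$, and put $Y=Q_b[\eps]$. It has virtual dimension $0$, and its trace is the coefficient of $\eps$ in the trace of $Y\to\Spec\C[\eps]$. Let $\widetilde E$ be the fiber of $\widetilde\cE$ at $b$, and let
$$\cK=\RHom(F,\widetilde E).$$
Identify $L'$ with $\det\RHom(\cF,E_b)^{-1}$. The canonical section of $\det\RHom(\cF,\widetilde E)^{-1}$ on $M'[\eps]$ lifts $\theta_{E_b}$, so it is the lift used to define $\psi$. Therefore
\begin{equation}\label{eq:psi}
\psi(s,\theta_{E_b})=\operatorname{Tr}\big(\widetilde s\cdot\theta(\cK)\big).
\end{equation}

Since $\Ext^2(V_b,E_b)=0$, the map $p:V_b\to E_b$ lifts to $\widetilde p:V_b\otimes\C[\eps]\to\widetilde E$. Then $\widetilde p\circ f$ is a section of $\cK$. We claim that its zero locus is the reduced point $y=(F_b\to V_b)$.

Let $\widetilde F$ be the fiber of $\widetilde p$, which is a deformation of $F_b$. It is not trivial. If it were, $\widetilde E$ would be the cone of a morphism $f_0+\eps f_1$ with $f_1\in\Ext^1(F_b,V_b)$, and its class would be $\pm\,p\circ f_1\circ e$. The Serre trace of this class is, up to sign, that of $e\circ p\circ f_1=0$. But it equals $1$ by the choice of $\widetilde E$.

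A null-homotopy of $\widetilde p\circ f$ is a factorization of $f$ through $\widetilde F$, and a non-zero map between objects of $M'$ is an isomorphism. So the zero locus is
$$\mathfrak M'\times_{\bM'}\Spec\C[\eps],$$
where $\bM'$ is the derived stack of stable objects of class $w$, and $\Spec\C[\eps]\to\bM'$ classifies $\widetilde F$. This has a single point. The tangent complex of $\mathfrak M'$ maps isomorphically onto the cohomology of $\RHom(F_b,F_b)[1]$ in degrees $-1$ and $0$. That of $\Spec\C[\eps]$ maps isomorphically onto the cohomology in degree $1$, because $\widetilde F$ is not trivial. Hence the tangent complex of the fiber product is acyclic, and the claim follows.

The cone of $f$ at $y$ is $E_b$. By \eqref{eq:psi} and Lemma \ref{lem:residue},
$$\psi(s,\theta_{E_b})=c_b\big(s(E_b)\big)\qquad\text{for all }s\in H,$$
with $c_b\neq0$. As $E_b$ runs through $M$, the evaluations at $E_b$ span $H^*$. So the linear map $H'\to H^*$ given by $\psi$ sends the span of the $\theta_E$ onto $H^*$. This span has therefore dimension at least $h$, which means that $\theta$ has rank $h$.\qed

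\section{Rigidity of the theta complex}\label{sec:rigid}

We call a possibly twisted perfect complex on a smooth projective variety \emph{rigid} if its global self-extensions satisfy $\Ext^{<0}=0$, $\Hom=\C$ and $\Ext^1=0$. The universal family $\cF$ on $S\times M'$ is rigid. This follows from the Leray spectral sequence, since $H^1(M',\cO)=H^0(M',T_{M'})=0$.

\begin{prop}\label{prop:rigid}
Let $v=(1,0,1-n)$, and let $\tau\in\Stab^\dagger(S)$ be generic for $v$. Then $M_\tau(v)$ has the following property.
\begin{itemize}
\item[(R)] For every smooth projective $Y$ and every rigid complex $\cF$ on $S\times Y$, possibly twisted by a Brauer class on $Y$, the complex $\cK=\RHom(\cF,\cE)$ on $M_\tau(v)\times Y$ is rigid.
\end{itemize}
\end{prop}

\begin{proof}
Property (R) is preserved by derived equivalences and, by Serre duality, by the derived dual. Addington \cite{Add} proves that the functor $\Phi:D^b(S)\to D^b(S^{[n]})$ given by the universal ideal sheaf satisfies $\Phi^R\Phi\simeq\bigoplus_{i=0}^{n-1}[-2i]$, at the level of kernels. For ideal sheaves we thus have
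$$\Ext^*(\cK,\cK)=\Ext^*(\cF,\cF)\otimes H^*(\PP^{n-1}),$$
and (R) holds. It remains to see that (R) passes across a wall.

Let $\sigma_0$ be a general point of a wall, and let $\tau_\pm$ be nearby points on its two sides. The classes of the $\sigma_0$-stable factors of objects of class $v$ lie in a lattice $\mathcal H\ni v$ of signature $(1,1)$. The class $v$ is \emph{minimal} if $(v,e)\geq0$ for every class $e\in\mathcal H$ of a $\sigma_0$-stable object with the phase of $v$. We need two results of Bayer and Macr\`i \cite[Proposition 6.8 and Section 8]{BM2}.
\begin{enumerate}
\item There is a primitive minimal $v_0\in\mathcal H$, with $v_0^2=v^2$, such that each of the spaces $M_{\tau_\pm}(v)$ is carried by an autoequivalence onto one of the spaces $M_{\tau_\pm}(v_0)$.
\item If $v$ is minimal and $\mathcal H$ contains an isotropic $u$ with $(u,v)=1$, then each of the spaces $M_{\tau_\pm}(v)$ is carried by an equivalence or an anti-equivalence onto the space of ideal sheaves of $n$ points on a K3 surface.
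\end{enumerate}
So we may assume that $v$ is minimal and that no such $u$ exists.

Let $\bU$ be the derived stack of $\sigma_0$-semistable objects of class $v$, stratified by either of $\tau_\pm$. For a stratum put $a=a_k$ and $b=b_k$. These classes are not proportional to $v$, and they pair non-negatively with $v$. We have
$$(a,b)=(a,v)-a^2=(b,v)-b^2\geq2.$$
Indeed, this is clear if $a^2<0$ or $b^2<0$. If one of the two classes is isotropic, its pairing with $v$ is neither $0$ nor $1$. If both have positive square, they lie in the same half of the positive cone, and $(a,b)^2>a^2b^2\geq4$.

Define $\cK$ on $\bU\times Y$ by the same formula, and let $G$ be the direct image on $\bU$ of $\cK^\vee\otimes\cK$. Its weights are differences $\lambda_i-\lambda_j$, so they are at most $\lambda_1-\lambda_r<\eta$. By Theorem \ref{thm:hl}, $R\Gamma(\bM,G)$ is the same for $\tau_+$ and $\tau_-$.

Finally, $R\Gamma(M,G)$ computes $\Ext^*(\cK,\cK)$, and the identity of $\cK$ lifts to $\bM$. The long exact sequence of \eqref{eq:triangle} then shows that $\cK$ is rigid if and only if $H^i(\bM,G)$ is zero for $i<-1$ and one-dimensional for $i=-1,0$.
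\end{proof}

\section{Strange duality for manifolds of K3$^{[n]}$-type}\label{sec:global}

\subsection{The bundles of sections}\label{sec:bundles}

Let $(X,L)$ be a $(v,w)$-marked manifold of period $t$. By the local Torelli theorem, its Kuranishi family lives over a neighborhood of $t$ in $\Omega$. The direct image of $L$ is there a vector bundle $\VV$ of rank $h$.

Two such families over a common open set are canonically isomorphic away from $\cW$. Locally on the base, the graphs of the isomorphisms of the fibers have bounded volume, because this volume is computed in $H^2$ from K\"ahler classes on the two families. By Bishop's theorem the isomorphism extends to a bimeromorphic map of the total spaces. These are smooth with trivial canonical bundle, so the map is an isomorphism in codimension one. It therefore identifies the two bundles $\VV$, up to a line bundle on the base.

The same applies to $\VV'$, and this defines $\PP(\VV\otimes\VV')$ over $\Omega$. The vector bundle
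$$\mathbb S=\operatorname{Sym}^h(\VV\otimes\VV')\otimes\det\VV^{-1}\otimes\det\VV'^{-1}$$
is globally defined as well. The map
\begin{equation}\label{eq:ver}
\nu:[\theta]\longmapsto\theta^h/\det\theta
\end{equation}
is a closed embedding of the non-degenerate locus of $\PP(\VV\otimes\VV')$ into $\mathbb S$, since it is an affine chart of the Veronese embedding.

\subsection{Theta divisors along families of K3 surfaces}

A period $t\in\Omega^\circ$ has a model as soon as the algebraic part of $\Lambda_t$ contains a hyperbolic plane. Indeed, we can identify this plane with $H^0(S)\oplus H^4(S)$ for a K3 surface $S$, which is projective because of $v$ and $w$. After changing the sign on $H^2(S)$ if necessary, $w+iv$ lies in the domain $\mathcal P_0^+(S)$, which is covered by $\Stab^\dagger(S)$ \cite[Theorem 1.1]{Br}.

\begin{lem}\label{lem:unique}
For $i=1,2$, let $S_i$ be a projective K3 surface with a Hodge isometry $\widetilde H(S_i,\mathbb Z)\simeq\Lambda_t$, and let $\tau_i\in\Stab^\dagger(S_i)$. If the two central charges agree, there is an equivalence $D^b(S_1)\simeq D^b(S_2)$ which respects the isometries and sends $\tau_1$ to $\tau_2$.
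\end{lem}

\begin{proof}
The induced Hodge isometry preserves the orientation of the positive directions. So it comes from a composition of standard equivalences \cite[Corollary 10.13]{Hu}, and these respect the components $\Stab^\dagger$ \cite{Ha}. By \cite[Theorem 1.1]{Br}, two points of $\Stab^\dagger(S_2)$ with the same central charge differ by an autoequivalence acting trivially on cohomology.
\end{proof}

Hence, if $t\notin\cW$ has a model, the point $\theta_t=[\theta]$ of $\PP(\VV\otimes\VV')$ depends only on $t$. It is non-degenerate by Theorem \ref{thm:k3}.

We say that a primitive sublattice $K\subset T$ of signature $(2,k)$ is \emph{admissible} if its orthogonal $K^\perp$ in $\Lambda$ contains a hyperbolic plane. This is automatic for $k\leq2$ \cite[Corollary 1.13.5]{Ni}. We put $\Omega_K=\Omega\cap\PP(K\otimes\C)$.

\begin{lem}\label{lem:family}
Let $K$ be admissible. Then $t\mapsto\theta_t$ is holomorphic on $\Omega_K\setminus\cW$. Moreover, let $x\in\Omega_K\cap\Omega^\circ$, and suppose that $a_T\notin K\otimes\mathbb Q$ for every class $a\perp x$ satisfying \eqref{eq:walls}. Then $\theta_t$ extends holomorphically to $x$, with a non-degenerate value.
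\end{lem}

\begin{proof}
The hypothesis on $x$ is empty if $x\notin\cW$, so we prove both statements together. Choose a model $(S,\sigma)$ of $x$.

Only finitely many $a\in\Lambda$ with $a^2\geq-2$ have bounded projection to the positive four-space spanned by $v$, $w$ and the real plane of $x$. So there are a neighborhood of $x$ and a ball $\mathfrak B$ around $w+iv$ in $K^\perp\otimes\C$ with the following property. For $t$ in this neighborhood, no central charge in $\mathfrak B$ vanishes on an algebraic $(-2)$-class of $\Lambda_t$, and every wall for $v$ or $w$ meeting $\mathfrak B$ comes from a class $a\perp t$ satisfying \eqref{eq:walls}.

By the hypothesis, no wall for $t=x$ contains $\mathfrak B$. Choose $\tau$ near $\sigma$, with central charge general in $\mathfrak B$. Then $\tau$ is generic for $v$ and $w$, and Theorem \ref{thm:k3} applies to it.

Write $K^\perp=U\oplus N$. Up to the action of $GL_2^+(\mathbb R)$, the central charge of $\tau$ is $\exp(\beta+i\omega)$ with $\beta,\omega\in N\otimes\mathbb R$. We may take $\beta$ and $\omega$ rational and general. An algebraic $(-2)$-class of $\Lambda_x$ orthogonal to $U$ and $N$ would lie in $T$, which is excluded because $x\in\Omega^\circ$. So we can identify $U^\perp$ with $H^2(S',\mathbb Z)$, for a K3 surface $S'$ on which $\omega$ is ample. Since $\beta,\omega$ are general, Bridgeland's geometric stability condition $\sigma_{\beta,\omega}$ is defined on $S'$. By Lemma \ref{lem:unique} we may assume that $S=S'$ and that $\tau$ is this condition, up to the group action.

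The surface $S$ belongs to an algebraic family of $N$-polarized K3 surfaces whose periods fill a neighborhood of $x$ in $\Omega_K$. Near $x$, the conditions $\sigma_{\beta,\omega}$ on the fibers form a stability condition over the base, with smooth and proper relative moduli spaces for $v$ and $w$; see \cite[Theorem 21.24 and Section 32]{BL} and \cite{Bo}. The relative theta divisor is a holomorphic section of $\PP(\VV\otimes\VV')$ near $x$, and it is non-degenerate at $x$.

For nearby $t\notin\cW$, the ball $\mathfrak B$ lifts to the stability manifold of the fiber and meets no wall. The moduli spaces at $t$ are therefore those of an adapted stability condition, and the value of our section is $\theta_t$.
\end{proof}

\subsection{An algebraic extension}

A period is \emph{rational} if its real plane is defined over $\mathbb Q$. Rational periods are dense in every $\Omega_K$.

\begin{lem}\label{lem:point}
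There is a rational period $p\notin\cW$ with a model in which $v=(1,0,1-n)$.
\end{lem}

\begin{proof}
Choose an isotropic $u_0\in\Lambda$ with $(u_0,v)=1$. Then $u_0$ and $v$ span a hyperbolic plane. Its complement is the K3 lattice, in which every vector lies in a hyperbolic plane. So there is a hyperbolic plane $\langle e,f\rangle$ orthogonal to $u_0,v,w$. Put
$$u=u_0+kw+e-\tfrac12(u_0+kw)^2f.$$
Then $u^2=0$ and $(u,v)=(u,f)=1$. Hence $u_T$ is primitive in $T^*$, and $u_T^2\to-\infty$ as $k\to\infty$. For large $k$, the hyperplane $u^\perp$ is not a component of $\cW$. Take a rational period on it outside $\cW$, and use the plane $\langle u,v\rangle$, with $-u=(0,0,1)$, to build the model.
\end{proof}

We fix such a $p$, and realize $\Omega$ as a bounded convex circled domain in $\C^{20}$ with center $p=0$. Let $T_p\subset T$ be the rank two lattice of $p$. Let $\mathfrak K$ be the set of primitive sublattices $K\subset T$ of rank four containing $T_p$; they are all admissible.

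The space $\C^{20}$ is the complexification of the orthogonal of $T_p$ in $T$. The domains $\Omega_K$, for $K\in\mathfrak K$, are cut out by the complexifications of its rational planes. Every complex line lies in the complexification of a real plane. Therefore:
\begin{equation}\label{eq:dense}
\parbox{0.82\textwidth}{the complex lines through $p$ whose trace on $\Omega$ lies in some $\Omega_K$, $K\in\mathfrak K$, are dense among all lines through $p$.}
\end{equation}
This remains true if we only allow those $K$ which avoid a given vector of negative square.

\begin{prop}\label{prop:branch}
There is a holomorphic non-degenerate section $\Theta$ of $\PP(\VV\otimes\VV')$ on a ball $D$ around $p$, with the following properties.
\begin{enumerate}
\item It agrees with $\theta_t$ on $D\cap\Omega_K$ for every $K\in\mathfrak K$.
\item There is an analytic hypersurface $A\supset\cW$ of $\Omega$ such that $\Theta$ can be continued analytically, as a non-degenerate section, along every path in $\Omega\setminus A$ starting in $D$.
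\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma$ be a torsion-free subgroup of finite index in the group of isometries of $\Lambda$ preserving $v$, $w$ and $\Omega$. The quotient $\Omega/\Gamma$ is quasi-projective. The two universal families descend to algebraic families over its Zariski open subset $\mathcal M=(\Omega\setminus\cW)/\Gamma$; see \cite{GHS} and \cite[Section 8]{Ma}. In particular, $\PP(\VV\otimes\VV')$ descends to an algebraic bundle over $\mathcal M$.

Take the model of Lemma \ref{lem:point}. Let $\mathcal G\to M$ be the $\mu_{2n-2}$-gerbe of stable objects $E$ with a trivialization of $\det\RHom(E_0,E)$. Define $\mathcal G'\to M'$ in the same way, using $F_0$. Since $\theta\neq0$, on $\mathcal G\times\mathcal G'$ we have $\RHom(\cF,\cE)=\mathcal T[-1]$ for a sheaf $\mathcal T$ of projective dimension one. This sheaf is rigid by Proposition \ref{prop:rigid}.

By proper base change, the two gerbes extend to the universal families over an \'etale neighborhood $\mathcal U$ of the image of $p$ in $\mathcal M$. The simple flat coherent sheaves on their fiber product have an algebraic moduli space $\mathcal S$, locally of finite type over $\mathcal U$ \cite{Li}. As $\Ext^1(\mathcal T,\mathcal T)=0$, it is unramified over $\mathcal U$ at $\mathcal T$. Its germ at this point is thus a closed subgerm of $(\Omega,p)$.

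Let $K\in\mathfrak K$. The relative moduli spaces in the proof of Lemma \ref{lem:family} are smooth, so $E_0$ and $F_0$ deform along $\Omega_K$. We obtain deformations of $\mathcal G$ and $\mathcal G'$, and a flat deformation of $\mathcal T$. Gerbes banded by finite groups deform uniquely, so these deformed gerbes are the ones chosen above. Hence the germ of $\mathcal S$ contains the germ of $\Omega_K$.

By \eqref{eq:dense}, a power series vanishing on all these germs is zero. Therefore $\mathcal S\to\mathcal M$ is \'etale at $\mathcal T$. On an irreducible \'etale neighborhood of $\mathcal T$, the Fitting divisor of the universal sheaf is an algebraic non-degenerate section of $\PP(\VV\otimes\VV')$. It defines $\Theta$ on a small ball $D$ disjoint from $\cW$, and (1) holds by the identity theorem.

The Zariski closure of the image of this section is generically finite over $\mathcal M$. Over a dense Zariski open subset of $\mathcal M$, it is finite \'etale and consists of non-degenerate tensors. Let $A$ be the preimage of a hypersurface of $\Omega/\Gamma$ containing the complement of this subset. This gives (2).
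\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

Uniqueness is clear, because the periods with a model are dense. We show that the section of Proposition \ref{prop:branch} has the required extension.

\medskip
\noindent\textit{A. The section $\Theta$ is single-valued on $\Omega\setminus A$.}
Take a loop in $\Omega\setminus A$ in general position, based in $D$, and contract it radially until it lies in $D$. The cylinder swept out misses the components of $A$ which are cones with vertex $p$. It meets the other components in finitely many points, on distinct rays. At each of these points $A$ is smooth and transverse to the complex line through $p$.

So $\pi_1(\Omega\setminus A)$ is generated by loops of two kinds. The first are the loops in $D\setminus A$. The second are the loops contained in a complex line through $p$, starting in $D$ and joined to the base point inside $D\setminus A$.

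Loops of the first kind do not change $\Theta$. By \eqref{eq:dense}, a loop of the second kind can be moved slightly so that it lies in some $\Omega_K$. Along it, the continuation of $\Theta$ is $\theta_t$, by Lemma \ref{lem:family} and the identity theorem. Since $\theta_t$ depends only on $t$, the monodromy is trivial. The same argument gives $\Theta_t=\theta_t$ on $\Omega_K\setminus A$ for every $K\in\mathfrak K$.

\medskip
\noindent\textit{B. The section $\Theta$ extends to $\Omega^\circ$ and remains non-degenerate.}
As $\nu$ in \eqref{eq:ver} is a closed embedding, it is enough to extend the section $\nu(\Theta)$ of the vector bundle $\mathbb S$. By Hartogs' theorem, we only need to do this at the general points of each component $A_1$ of $A$ which meets $\Omega^\circ$. If $\nu(\Theta)$ extends across a non-empty open subset of $A_1$, it extends at all general points of $A_1$, by the identity theorem applied to its Laurent coefficients.

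If $A_1$ is a cone with vertex $p$, it meets $D$, and we are done. Otherwise, take a general point of $A_1$. Near it there are coordinates $(y,z)\in\C^{19}\times\C$ in which $A=\{z=0\}$ and the lines through $p$ are given by $y=\text{const}$. Write
$$\nu(\Theta)=\sum_{j\in\mathbb Z}c_j(y)z^j.$$
By \eqref{eq:dense}, for a dense set of values of $y$ the line lies in some $\Omega_K$. If $A_1$ is a hyperplane $a^\perp$ of $\cW$, we may also require $a_T\notin K\otimes\mathbb Q$. No other component of $\cW$ passes through $x=(y,0)$, so Lemma \ref{lem:family} applies to $x$. It shows that $\nu(\Theta)$ is holomorphic at $z=0$ on this line.

Thus, for $j<0$, the function $c_j$ vanishes on a dense set. Hence it is zero, and $\nu(\Theta)$ extends.

\medskip
\noindent\textit{C. We have $\Theta_t=\theta_t$ for every $t\notin\cW$ with a model.}
For $K\in\mathfrak K$, both sections are holomorphic on the connected set $\Omega_K\setminus\cW$, and they agree near $p$. So they agree on all of it. Every rational period $q$ lies in such an $\Omega_K$, since we may take $K\supset T_p+T_q$. This proves the assertion for rational periods.

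Finally, let $t\notin\cW$ have a model $S$. Let $K$ be the orthogonal of $v$, $w$ and $H^0(S)\oplus H^4(S)$. Then $K$ is admissible and $t\in\Omega_K$. The two sections are continuous on $\Omega_K\setminus\cW$ and agree at its rational periods, which are dense. This completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
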